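\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{co}[thry]{Corollary}
\newtheorem{lm}[thry]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathfrak M}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}
\title{Families of class $VII$ surfaces and the topology of their moduli stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We determine the homotopy type of the moduli stack of minimal class $VII$ surfaces with $b_2=b$, for every $b\geq1$. It is the homotopy quotient of $(S^3)^b$ by an explicit action of $U(1)^b\rtimes\Z_b$. In degrees at most $2b$ its Betti numbers count binary necklaces, and in all higher degrees they equal $1$.

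For the larger stack of all class $VII$ surfaces with $\pi_1\simeq\Z$ and $b_2=b$ we prove two further results. Its maximal Hausdorff quotient is the symmetrized bidisk, independently of $b$. Its fundamental group is the extended affine Weyl group $(\Z^b/\Z)\rtimes\mathfrak S_b$.

The proofs use the recent Global Spherical Shell theorem and a version with parameters of the constructions of Kato and Dloussky.
\end{abstract}

\section{Introduction}

\subsection{The main results}

A compact complex surface belongs to class $VII$ if it has $b_1=1$ and Kodaira dimension $-\infty$. Those with $b_2=0$ are the Hopf and the Inoue surfaces \cite{LYZ}, \cite{Te1}. The Global Spherical Shell conjecture predicted that a minimal one with $b_2>0$ contains a non-separating copy of a neighborhood of $S^3\subset\C^2$. Teleman proved it for $b_2=1$ using instantons \cite{Te2}. A proof for all $b_2$ appeared in the preprint \cite{Op}, and a detailed account in \cite{Li}.

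With the list of surfaces complete, the remaining part of the classification problem is to understand how they vary. The members of a connected family can have different configurations of curves, and an exceptional curve can disappear in a limit \cite{DT}.

Fix $b\geq 1$. Let $\M_b$ be the moduli stack of class $VII$ surfaces with $\pi_1\simeq\Z$ and $b_2=b$, and let $\M_b^{\min}$ be its minimal locus. By the shell theorem, $\M_b^{\min}$ contains {\it all} minimal class $VII$ surfaces with $b_2=b$. We state everything in terms of families, so no theory of stacks is needed.

Two $C^\infty$ families of minimal surfaces over a manifold $S$ are {\it concordant} if they are the restrictions to $S\times\{0\}$ and $S\times\{1\}$ of such a family over $S\times\R$. Let $T=U(1)^b$, with coordinates $t_i$ indexed by $\Z_b$. Let it act on the $i$-th factor $S^3\subset\C^2$ of $(S^3)^b$ by
\begin{equation}\label{action}
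t\cdot(z,w)=\big(t_{i-1}t_i^{-2}t_{i+1}\,z,\ t_{i-1}t_i^{-1}t_{i+1}^{-1}\,w\big)\ .
\end{equation}
Together with the cyclic shift of indices this gives an action of $\Gamma:=T\rtimes\Z_b$. Put
$${\cal B}_b:=E\Gamma\times_\Gamma (S^3)^b\ .$$
Let $N(b,k)$ be the number of $k$-element subsets of $\Z_b$ up to translation.

\begin{thry}\label{main}
The stack $\M_b^{\min}$ has the homotopy type of ${\cal B}_b$. Precisely, for every manifold $S$, the concordance classes of $C^\infty$ families of minimal class $VII$ surfaces with $b_2=b$ over $S$ are in natural bijection with the homotopy classes of maps $S\to{\cal B}_b$. Moreover
$$\sum_{j\geq0}\dim H^j({\cal B}_b,\Q)\,t^j=\sum_{k=0}^bN(b,k)\,t^{2k}+\frac{t^{2b+1}}{1-t}\ .$$
\end{thry}

In particular $\M_b^{\min}$ is connected, with $\pi_1=\Z_b$, $\pi_2=\Z^b$ and $\pi_k=\pi_k(S^3)^b$ for $k\geq3$.

The next two theorems concern $\M_b$, which contains also the blown up Hopf surfaces. A {\it continuous} (respectively {\it holomorphic}) {\it invariant} is a map from the set of isomorphism classes in $\M_b$ to a Hausdorff space (respectively a Hausdorff complex space) which is continuous (respectively holomorphic) along every holomorphic family with smooth base. Consider the symmetrized bidisk
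$$\G:=\{(\alpha+\beta,\alpha\beta)\ |\ |\alpha|<1,\ |\beta|<1\}\subset\C^2\ .$$

\begin{thry}\label{coarse}
There is a surjective holomorphic invariant $\chi=(\tau,\delta):\M_b\to\G$ such that $\delta(X)\neq0$ if and only if $X$ is a blown up Hopf surface. Every continuous invariant has the form $g\circ\chi$ for a unique continuous map $g$ on $\G$. If the invariant is holomorphic, so is $g$.
\end{thry}

Put $W_b:=(\Z^b/\Z)\rtimes\mathfrak S_b$, where $\Z$ is embedded diagonally.

\begin{thry}\label{pi}
The stack $\M_b$ is connected and its fundamental group is $W_b$. The monodromy morphism from $W_b$ to the smooth mapping class group of the underlying 4-manifold is injective.
\end{thry}

These theorems take the classification as an input, and their proofs are much more elementary than those of \cite{Te2} or \cite{Op}. Without \cite{Op} they remain valid for the surfaces which contain a shell. We do not determine the higher homotopy of $\M_b$.

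The closest earlier work is the following. Dloussky \cite{Dl1} described the minimal surfaces with a shell by contracting germs, and introduced the trace $\tau$. Oeljeklaus and Toma \cite{OT} constructed moduli spaces for a {\it fixed} configuration of curves. Families in which the configuration changes are studied in \cite{Dl2} and \cite{DT}, and the latter paper considers the moduli stack explicitly. For $b=0$, the stack of Hopf surfaces and its map to the space of eigenvalues were studied by Meersseman \cite{Me} and Fromenteau \cite{Fr}. Describing homotopy types by concordance classes follows \cite{MW}.

\subsection{Kato's construction revisited}

Let $B\subset\C^2$ be a ball. A {\it Kato datum} is a pair $(\pi,\sigma)$, where $\pi:\hat B\to B$ is a composition of $b$ blow-ups of points, and $\sigma$ is a holomorphic embedding of a neighborhood of $\bar B$ into $\hat B$. Gluing the two boundary spheres of $\hat B\setminus\sigma(B)$ by $\sigma\circ\pi$ produces a surface $X(\pi,\sigma)$. Put $F:=\pi\circ\sigma$.

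The theorem below collects results of Kato \cite{Ka} and Dloussky \cite{Dl1}. Its first part uses also the classification quoted above, and Kodaira's result that a Hopf surface with $\pi_1\simeq\Z$ is primary.

\begin{thry}\label{kato}
\begin{enumerate}
\item The surfaces in $\M_b$ are exactly the surfaces $X(\pi,\sigma)$.
\item $F$ has a unique fixed point $o$. The iterates of $F$ converge to $o$ uniformly, and the eigenvalues of $dF_o$ have modulus less than $1$.
\item If $\det dF_o\neq0$, then $X(\pi,\sigma)$ is a $b$-fold blow-up of the primary Hopf surface defined by the germ $(F,o)$. If $\det dF_o=0$, it contains a cycle of rational curves and is not a blown up Hopf surface.
\item Let $O_0,\dots,O_{b-1}$ be the successive centers of $\pi$, and put $O_b:=\sigma(O_0)$. The surface is minimal if and only if, for $0\leq i<b$, the point $O_{i+1}$ lies on the exceptional curve over $O_i$.
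\end{enumerate}
\end{thry}

The universal cover $Y$ of $X(\pi,\sigma)$ is a doubly infinite chain of copies of $\hat B\setminus\sigma(B)$. We write $\gamma$ for the deck transformation induced by $F$. The exceptional classes of all the blow-ups in this chain form an orthogonal basis of $H_2(Y,\Z)$. This basis has the intrinsic description
\begin{equation}\label{exc}
{\cal E}(X)=\{e\in H_2(Y,\Z)\ |\ e^2={\cal K}_Y\cdot e=-1\}\ ,
\end{equation}
and the deck group acts freely on it with $b$ orbits.

\subsection{The strategy of the proof}

We show first that every family is locally given by a family of Kato data.

In the minimal case the centers $O_i$ are intrinsic. A family of surfaces is therefore the same thing as a family of cyclic diagrams of germs, each germ being identified with a germ of the blow-up of the previous one. These diagrams have complicated normal forms, but normal forms are irrelevant up to concordance: the contraction condition involves only the linear parts of the identifications, so all higher terms can be scaled away. What is left is ${\cal B}_b$. Its cohomology is the Koszul homology of $b$ quadrics, whose sum turns out to be a sum of squares.

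For Theorems \ref{coarse} and \ref{pi} we work on the dense set of blown up linear Hopf surfaces. The torus action on a Hopf surface makes the position of the centers invisible to continuous invariants. Besides the loops which permute ${\cal E}(X)$, one finds a single loop, along which $\delta$ winds around $0$. An explicit quadratic germ shows that this loop bounds a disk centered at a surface with $\delta=0$.

\section{Background material}

\subsection{Complete families of Kato data}

A family is {\it complete} at a point if every small deformation of the corresponding fiber is induced from it, compatibly with the given identification of that fiber. By the theorems of Kodaira--Spencer and Kuranishi \cite{Ku}, a holomorphic family with smooth base whose Kodaira--Spencer map is surjective at a point is complete at all nearby points, both for holomorphic and for $C^\infty$ deformations.

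The stability of shells under deformation is known. We prove the form of it that we need. Here $b=0$ is allowed, and $\Theta$ denotes the tangent sheaf.

\begin{lm}\label{complete}
Every Kato datum belongs to a holomorphic family of Kato data over a polydisk whose associated family of surfaces is complete at every point.
\end{lm}

\begin{proof}
Choose concentric balls $B'\Subset B\Subset B''$, so close to $B$ that $\sigma$ is defined near $\bar B''$ and that $B'$ contains $F(\bar B'')$ and the images of the centers. Let $\hat B''$ be the corresponding blow-up of $B''$, and put
$$\Sigma:=B''\setminus\bar B'\ ,\qquad A:=\hat B''\setminus\sigma(\bar B')\ .$$
The surface $X=X(\pi,\sigma)$ is obtained from $A$ by identifying the images of the two embeddings $\iota:=\pi^{-1}$ and $\sigma$ of $\Sigma$. The Mayer--Vietoris sequence reads
\begin{equation}\label{MV}
H^0(\Sigma,\Theta)\longrightarrow H^1(X,\Theta)\longrightarrow H^1(A,\Theta)\xrightarrow{\ \iota^*-\sigma^*\ }H^1(\Sigma,\Theta)\ .
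\end{equation}

Let $\xi\in H^1(A,\Theta)$ satisfy $\iota^*\xi=\sigma^*\xi=:\eta$. We claim that $\eta=0$. For $\theta\in H^0(B'',\Omega^1\otimes{\cal K})$, the contraction of $\eta$ with $\theta$ is represented by a closed $(2,1)$-form. Let $\langle\eta,\theta\rangle$ be its integral over $\partial B$. Stokes' formula on $A$, applied to the contraction of $\xi$ with $\pi^*\theta$, gives
$$\langle\eta,\theta\rangle=\langle\eta,F^*\theta\rangle\ .$$
The iterates $F^k$ converge to a constant map, so $(F^k)^*\theta\to0$. Hence $\langle\eta,\theta\rangle=0$ for every $\theta$. By Serre--Martineau duality, this pairing identifies $H^1(\Sigma,\Theta)$ with the dual of the space of sections of $\Omega^1\otimes{\cal K}$ near $\bar B'$. Polynomial sections are dense in that space, which proves the claim.

It follows that $\xi$ extends to a class in $H^1(\hat B'',\Theta)$. For the blow-up $p:Z'\to Z$ of a point $x$ one has $p_*\Theta_{Z'}=\mathfrak m_x\Theta_Z$ and $R^1p_*\Theta_{Z'}=0$. This gives an exact sequence
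$$T_xZ\longrightarrow H^1(Z',\Theta)\longrightarrow H^1(Z,\Theta)\ ,$$
whose first arrow is the Kodaira--Spencer map of moving $x$. By induction, the $2b$-parameter family obtained by moving the successive centers has Kodaira--Spencer map onto $H^1(\hat B'',\Theta)$.

The embedding $\sigma$ extends to this family. Indeed, its image has a Stein neighborhood in the total space by Siu's theorem, and there one can lift and integrate the coordinate vector fields of the base. The resulting family of surfaces realizes all of $H^1(X,\Theta)$ modulo the image of $H^0(\Sigma,\Theta)$ in (\ref{MV}).

Finally, a vector field $v$ on $\Sigma$ extends to $B''$ by Hartogs' theorem. Its class is realized, up to sign, by replacing $\sigma$ with $\sigma\circ(\mathrm{id}+sv)$. Adding finitely many such parameters makes the Kodaira--Spencer map surjective.
\end{proof}

\subsection{The spectrum}

\begin{pr}\label{spectrum}
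The pair $\chi(X)=(\tau,\delta):=(\mathrm{tr}\,dF_o,\det dF_o)\in\G$ and the generator $\gamma$ of $\pi_1(X)$ depend only on the surface $X=X(\pi,\sigma)$. In a holomorphic family, $\chi$ is holomorphic and $\gamma$ is locally constant.
\end{pr}

\begin{proof}
By Theorem \ref{kato}, the condition $\delta\neq0$ is intrinsic. When it holds, $\gamma$ is the contraction defining the minimal model of $X$ and $\chi$ is read off from its differential at the origin. So both are intrinsic in this case.

In a family of Kato data the fixed point, and hence $\chi$, is holomorphic by the implicit function theorem.

Now take two data for the same surface, and deform the first by $\sigma_c(z):=\sigma(z+c)$. Let $o'$ be a point near $o$ with $\det dF_{o'}\ne0$, and take $c=o'-F(o')$. Then $\pi\circ\sigma_c$ fixes $F(o')$ and has invertible differential there. Thus $\delta\neq0$ for arbitrarily small values of $c$. By Lemma \ref{complete} this deformation is also given by a family of data extending the second datum. The two definitions of $\chi$ and $\gamma$ agree where $\delta\neq0$, so they agree at $c=0$.

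The last assertion follows from Lemma \ref{complete}.
\end{proof}

Let $\G^\circ\subset\G$ be the dense open set of {\it non-resonant} points, defined by $\alpha\beta\neq0$ and by $\alpha\neq\beta^m$, $\beta\neq\alpha^m$ for all $m\geq1$. By Poincar\'e's theorem, a contracting germ with such eigenvalues is linearizable, holomorphically in parameters. Moreover, any conjugacy between two non-resonant linear contractions is linear.

We call a surface in $\M_b$ {\it generic} if it is the blow-up at $b$ distinct points of a Hopf surface with non-resonant spectrum.

\begin{lm}\label{dense}
In a family which is complete at every point of a connected base $S$, the set $S^\circ$ of generic fibers is open, dense and connected.
\end{lm}

\begin{proof}
We have just seen that every surface has small deformations with $\delta\neq0$. A blown up Hopf surface has generic small deformations, obtained by separating the centers and perturbing the eigenvalues. So $S^\circ$ is dense.

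On $\{\delta\neq0\}$ the resonances are locally finite in number. There the family can be locally blown down to a family of Hopf surfaces, by Kodaira's stability of exceptional curves \cite{Ko}, and the coincidence of two centers is an analytic condition. Thus $S^\circ$ is obtained from $S$ by removing a proper closed analytic subset twice in succession.
\end{proof}

\begin{lm}\label{section}
Every point of $\G$ has a neighborhood $U$ carrying a holomorphic family $(X_z)_{z\in U}$ in $\M_b$ with $\chi(X_z)=z$.
\end{lm}

\begin{proof}
Near a point with $\delta\neq0$, take the Hopf surfaces defined by the companion matrices $\left(\begin{smallmatrix}0&1\\-\delta&\tau\end{smallmatrix}\right)$ and blow up $b$ disjoint sections.

Near a point $(\tau_0,0)$ consider
\begin{equation}\label{germ}
F(x,y)=(y,\ \tau y-\delta x+xy)=(\delta,\tau\delta)+\big(y-\delta,\ (y-\delta)(x+\tau)\big)\ .
\end{equation}
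Then $F(0)=0$ and $dF_0$ is the companion matrix. Choose a Hermitian norm for which $\|dF_0\|<1$ at $(\tau_0,0)$, and a small ball $B$ for this norm. For parameters close to $(\tau_0,0)$ we have $F(\bar B)\subset B$ and $(\delta,\tau\delta)\in B$.

The second expression in (\ref{germ}) shows that $F=\pi\circ\sigma$, where $\pi$ is the blow-up at $(\delta,\tau\delta)$ and $\sigma(x,y)=(y-\delta,x+\tau)$ in its standard chart. This gives the required family in $\M_1$. For $b>1$, blow up in addition $b-1$ distinct constant points of the shell.
\end{proof}

\section{The moduli stack of minimal surfaces}

In this section families are of class $C^\infty$, and maps between them are $C^\infty$ and holomorphic on fibers.

\subsection{Cycles of germs}

A {\it cycle of germs} consists of the following data, indexed by $i\in\Z_b$:
\begin{itemize}
\item a germ of smooth surface $(Z_i,O_i)$;
\item a line $\ell_i\subset T_{O_i}Z_i$, regarded also as a point of the blow-up $\hat Z_i$ at $O_i$;
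\item an isomorphism $\varphi_i:(Z_{i+1},O_{i+1})\to(\hat Z_i,\ell_i)$.
\end{itemize}
Let $f_i:Z_{i+1}\to Z_i$ be $\varphi_i$ followed by the blow-down. Its differential at $O_{i+1}$ has image $\ell_i$, so it restricts to a linear map $a_i:\ell_{i+1}\to\ell_i$. The eigenvalues of the differential of $F:=f_0\circ\dots\circ f_{b-1}$ are $0$ and
\begin{equation}\label{trace}
\tau=a_0a_1\cdots a_{b-1}\in\mathrm{End}(\ell_0)=\C\ .
\end{equation}
The cycle is {\it contracting} if $|\tau|<1$.

A contracting cycle defines a surface. Choose a small ball $B\subset Z_0$ centered at $O_0$, for a norm with $\|dF\|<1$. Extending the cycle periodically gives an infinite tower of blow-ups
$$\dots\longrightarrow B_2\longrightarrow B_1\longrightarrow B_0=B$$
with centers $O_k\in B_k$, and $F$ lifts to an embedding $\sigma:B\to B_b$. This is a Kato datum, and its surface $X$ is minimal by Theorem \ref{kato}.

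To see that $X$ does not depend on $B$, put $U(B):=\bigcup_k(B_k\setminus\{O_k\})$. This is the inverse limit of the tower with one point $\infty$ removed. The map $F$ lifts to an open embedding $\gamma:U(B)\to U(B)$, and $X$ is the quotient of $U(B)$ by the relation $y\sim\gamma y$. If $B'\subset B$ is another admissible ball, then $\gamma^kU(B)\subset U(B')\subset U(B)$ for large $k$. So the two quotients are canonically isomorphic. In particular the construction works for families, the balls being chosen locally on the base.

The universal cover is $Y=\bigcup_k\gamma^{-k}U(B)$, and $\infty$ is one of its two ends. Every compact curve in $U(B)$ is contracted in $B$. Hence the compact irreducible curves of $Y$ are exactly the strict transforms $C_k$ of the exceptional curves over the $O_k$, extended to all $k\in\Z$ by $\gamma C_k=C_{k+b}$.

Their order is intrinsic. In the basis (\ref{exc}) one has
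$$[C_k]=e_k-e_{k+1}-\dots-e_{k+m_k}\ ,\qquad m_k\geq1\ .$$
The relation ``$e_j$ occurs with coefficient $-1$ in the curve in which $e_k$ has coefficient $+1$'' therefore generates the usual order on $\Z$.

A {\it base curve} of $X$ is the image of one of the $C_k$. By what we have just seen, the base curves form a $\Z_b$-torsor. The surface defined by a cycle comes with the base curve $C_0$. The following is the version with parameters of Dloussky's correspondence \cite{Dl1}.

\begin{pr}\label{equiv}
This construction is an equivalence between families of contracting cycles of germs and families in $\M_b^{\min}$ endowed with a base curve. Shifting the indices corresponds to changing the base curve.
\end{pr}

\begin{proof}
Both kinds of families can be glued, so we work locally on the base. By Lemma \ref{complete}, a family of surfaces is given by a $C^\infty$ family of Kato data. If the fibers are minimal, Theorem \ref{kato} shows that the germs at the centers form a family of contracting cycles. This family defines the given surfaces.

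It remains to compare isomorphisms. An isomorphism of surfaces respecting base curves has a unique lift to the universal covers which sends $C_0$ to $C'_0$. Since the order is intrinsic, the lift sends $C_k$ to $C_k'$ for all $k$. It therefore commutes with $\gamma$ and sends $\infty$ to $\infty$.

The map $U(B)\cup\{\infty\}\to B_k$ is proper, and its fiber over $O_k$ is $\bigcup_{j\geq k}C_j\cup\{\infty\}$. Away from this fiber it is an isomorphism. Consequently the lift induces an isomorphism between punctured neighborhoods of $O_k$ and $O'_k$, whose size is locally uniform on the base. It extends across $O_k$ by Hartogs' theorem. The extension is given by a Cauchy integral, so it is $C^\infty$ in the parameters.

These isomorphisms of germs are $b$-periodic. They commute with the $f_k$ on a dense set, hence everywhere. So they form an isomorphism of cycles. It induces the given isomorphism of surfaces, since the two lifts agree on an open set. It is the only one which does so, since it was recovered from that lift.
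\end{proof}

\subsection{A linear model}

Let $\T=U(1)^{2b}$. We write its characters additively, with basis $x_i$, $y_i$, $i\in\Z_b$. Let $\T$ act on $\GL_2(\C)^b$ by regarding the $i$-th matrix as a map
$$g_i:\C_{x_{i+1}}\oplus\C_{y_{i+1}}\longrightarrow\C_{x_i}\oplus\C_{y_i-x_i}\ .$$
This action extends to $\T\rtimes\Z_b$. The product $\tau(g)$ of the upper left entries of the $g_i$ is invariant. Put
$$\Omega:=\{g\in\GL_2(\C)^b\ |\ |\tau(g)|<1\}\ .$$
A {\it linear datum} over $S$ is a principal $\T\rtimes\Z_b$-bundle with an equivariant map to $\Omega$.

\begin{pr}\label{linear}
Concordance classes of families in $\M_b^{\min}$ over $S$ correspond bijectively and naturally to concordance classes of linear data over $S$.
\end{pr}

\begin{proof}
Pass to the principal $\Z_b$-cover of $S$ formed by the base curves, and apply Proposition \ref{equiv}. All choices below are made for $i=0$ on this cover and then transported by $\Z_b$, so they are equivariant.

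Choose Hermitian metrics on the bundles $V_i:=T_{O_i}Z_i$, and write $V_i=\ell_i\oplus m_i$ orthogonally. Choose also fiberwise holomorphic charts $(Z_i,O_i)\to(V_i,0)$ tangent to the identity. They exist locally on the base and can be patched by a partition of unity. Both kinds of choices form convex sets.

In these charts $(\hat Z_i,\ell_i)$ is the germ at $0$ of $\ell_i\oplus\mathrm{Hom}(\ell_i,m_i)$, and the blow-down is $(u,v)\mapsto u+v(u)$. The family of cycles thus consists of Hermitian line bundles $\ell_i$, $m_i$ and invertible germs
$$\varphi_i:(\ell_{i+1}\oplus m_{i+1},0)\longrightarrow\big(\ell_i\oplus\mathrm{Hom}(\ell_i,m_i),0\big)\ .$$
The map $a_i$ is the upper left entry of $g_i:=d\varphi_i(0)$. By (\ref{trace}), the bundles $\ell_i$, $m_i$ and the maps $g_i$ form a linear datum. By convexity, its concordance class depends only on that of the family.

Conversely, a linear datum gives a family of contracting cycles by taking $\varphi_i=g_i$, and the linear datum of this family is the one we started with.

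Finally, put $\varphi_i^s(z):=s^{-1}\varphi_i(sz)$ for $s\neq0$, and $\varphi_i^0:=g_i$. These germs depend smoothly on $s\in\R$ and have linear part $g_i$. They form a family of contracting cycles joining the given family to the one defined by its linear datum. So the two constructions are inverse on concordance classes.
\end{proof}

Concordance classes of linear data are classified by maps to the homotopy quotient of $\Omega$ by $\T\rtimes\Z_b$. The first assertion of Theorem \ref{main} therefore follows from the next lemma.

\begin{lm}
This homotopy quotient is homotopy equivalent to ${\cal B}_b$.
\end{lm}

\begin{proof}
The homotopy $g\mapsto(1+s|\tau(g)|)^{-1}g$, $s\in[0,1]$, is equivariant and preserves $\Omega$. For $s=1$ it maps $\GL_2(\C)^b$ into $\Omega$. Together with the polar decomposition, it shows that $\Omega$ is equivariantly homotopy equivalent to $U(2)^b$.

The determinant of $g_i$ has weight $y_i-x_{i+1}-y_{i+1}$. These $b$ characters and the $y_i$ form a basis of the character lattice. So $\T$ acts transitively on the target of $\det:U(2)^b\to U(1)^b$. The stabilizer of $1$ is the torus $T$ with basic characters $y_i$, on which
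\begin{equation}\label{xy}
x_{i+1}=y_i-y_{i+1}\ .
\end{equation}
Hence $U(2)^b=(\T\rtimes\Z_b)\times_\Gamma SU(2)^b$. Identify $SU(2)$ with $S^3$ by taking the first row. Its two entries have weights
$$x_i-x_{i+1}=y_{i-1}-2y_i+y_{i+1}\ ,\qquad x_i-y_{i+1}=y_{i-1}-y_i-y_{i+1}\ .$$
This is the action (\ref{action}).
\end{proof}

\subsection{The Betti numbers}

Let $\tilde{\cal B}_b:=ET\times_T(S^3)^b$. The rational cohomology of ${\cal B}_b$ is the $\Z_b$-invariant part of that of $\tilde{\cal B}_b$. Put $R:=H^*(BT,\Q)=\Q[y_i\,|\,i\in\Z_b]$, graded for the moment by polynomial degree, and define $x_i\in R$ by (\ref{xy}).

The space $\tilde{\cal B}_b$ is a fiber product of $b$ sphere bundles over $BT$, with Euler classes
$$q_i=(x_i-x_{i+1})(x_i-y_{i+1})=x_i^2-x_iy_i+x_{i+1}y_{i+1}\ .$$
Thus the $E_4$-term of its Serre spectral sequence is the Koszul complex $R\otimes\Lambda^\bullet E$ of $(q_i)_{i\in\Z_b}$. Here $E$ is the regular representation of $\Z_b$, placed in polynomial degree $2$. Let $H_j$ be the homology of this complex. Let $I$ be the ideal generated by the $q_i$, and $\mathfrak p\supset I$ the ideal generated by the $x_i$.

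\begin{lm}\label{line}
The zero set of $I$ in $\C^b$ is the line defined by $\mathfrak p$, and $\mathfrak p/I$ has finite length.
\end{lm}

\begin{proof}
Each $q_i$ is a product of rational linear forms. So the zero set of $I$ is a finite union of linear subspaces, each spanned by its real points. The sum of the $q_i$ telescopes:
$$\sum_iq_i=\sum_ix_i^2\ .$$
Therefore the real zeros, and hence all zeros, lie on the line $y_0=\dots=y_{b-1}$.

At a non-zero point of this line the factors $x_i-y_{i+1}$ are units, so $I$ is locally generated by the differences $x_i-x_{i+1}$. These generate $\mathfrak p$, because $\sum x_i=0$. Hence $\mathfrak p/I$ is supported at the origin.
\end{proof}

The ideal $I$ has grade $b-1$ and is given by $b$ generators. By the depth sensitivity and self-duality of the Koszul complex (\cite{BH}, section 1.6), one has $H_j=0$ for $j\geq2$, and there is a natural isomorphism
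$$H_1\simeq\Ext_R^{b-1}(R/I,R)\otimes\Lambda^bE\ .$$
A module of finite length has $\Ext^j_R(\,\cdot\,,R)=0$ for $j<b$. By Lemma \ref{line} we may therefore replace $I$ by $\mathfrak p$, and obtain
$$H_1\simeq R/\mathfrak p\otimes\Lambda^{b-1}(\mathfrak p_1)^\vee\otimes\Lambda^bE\ ,$$
where $\mathfrak p_1$ is the span of the $x_i$.

The representation $\mathfrak p_1$ is the regular one modulo the trivial one, so it has the same determinant as $E$. The action on $R/\mathfrak p$ is trivial. Hence $\Z_b$ acts trivially on $H_1$. Its generator has degree $2b-(b-1)=b+1$, so its Hilbert series is $u^{b+1}/(1-u)$.

Let $\rho\in\Z_b$ have order $m$. Its graded Lefschetz number on the Koszul complex is
$$\frac{(1-u^{2m})^{b/m}}{(1-u^m)^{b/m}}=(1+u^m)^{b/m}\ .$$
The graded trace of $\rho$ on $H_0$ is therefore $(1+u^m)^{b/m}+u^{b+1}/(1-u)$. The first summand counts the $\rho$-invariant subsets of $\Z_b$ by their size. Averaging over $\rho$ shows that the invariant part of $H_0$ has Hilbert series
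$$\sum_{k=0}^bN(b,k)u^k+\frac{u^{b+1}}{1-u}\ .$$

The $E_5$-term is concentrated in the rows $0$ and $3$, so there are no further differentials. Polynomial degree $d$ corresponds to cohomological degree $2d$ in $H_0$, and to $2d-1$ in $H_1$. The Poincar\'e series of ${\cal B}_b$ is thus
$$\sum_{k=0}^bN(b,k)t^{2k}+\frac{t^{2b+2}+t^{2b+1}}{1-t^2}\ .$$
This completes the proof of Theorem \ref{main}. \qed

\section{Continuous invariants}

From now on families are holomorphic and their fibers need not be minimal.

\begin{lm}\label{const}
A continuous invariant $f$ is constant on $\chi^{-1}(z)$ for every $z\in\G^\circ$.
\end{lm}

\begin{proof}
The surfaces in $\chi^{-1}(z)$ are the $b$-fold blow-ups of the single Hopf surface $H=(\C^2\setminus\{0\})/\langle\mathrm{diag}(\alpha,\beta)\rangle$. Each is a limit of blow-ups of $H$ at points $(u_i,v_i)\in(\C^*)^2$, $1\leq i\leq b$, such that the $u_i$ are distinct modulo $\alpha^\Z$ and the $v_i$ are distinct modulo $\beta^\Z$. It suffices to treat these. Write $f(u,v)$ for the value of $f$ on such a blow-up.

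The diagonal torus acts on $H$, so $f(u,v)=f(u,sv)$ for $s\in\C^*$. The centers remain distinct at $s=0$. By continuity and the Hausdorff property, $f(u,v)=f(u,0)$. In the same way $f(u,v)=f(0,v)$. The conditions on $u$ and on $v$ are independent of each other, so $f(u,v)$ depends on neither.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coarse}]
The properties of $\chi$ follow from Theorem \ref{kato}, Proposition \ref{spectrum} and Lemma \ref{section}.

Let $f$ be a continuous invariant. By Lemma \ref{const} it defines a map $g$ on $\G^\circ$. For a family as in Lemma \ref{section}, the map $z\mapsto f(X_z)$ is a continuous extension of $g$ to $U$. Since $\G^\circ$ is dense, these extensions glue to a continuous map $g$ on $\G$. It is holomorphic if $f$ is.

The invariants $f$ and $g\circ\chi$ agree on generic surfaces. By Lemmas \ref{complete} and \ref{dense} they agree everywhere. Uniqueness follows from the surjectivity of $\chi$.
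\end{proof}

Since $\G$ is bounded, we obtain:

\begin{co}
Let $S$ be a connected complex manifold on which bounded holomorphic functions are constant, for instance a compact or a quasi-projective one. In any family in $\M_b$ over $S$ the spectrum $\chi$ is constant. In particular, if one fiber is a blown up Hopf surface, then all are.
\end{co}

\section{Families of marked surfaces}

A {\it covering} of $\M_b$ assigns to every family with smooth base a covering space of that base, compatibly with isomorphisms and base change. The fundamental group of $\M_b$ is the group which classifies coverings.

A {\it marking} of $X$ is an ordered system $(e_1,\dots,e_b)$ of representatives of the $\gamma$-orbits in ${\cal E}(X)$, taken up to simultaneous translation by $\gamma$. The generator $\gamma$ is canonical by Proposition \ref{spectrum}, so the markings form a principal $W_b$-covering of $\M_b$. We show that it is the universal covering.

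\begin{pr}\label{simply}
Every covering ${\cal C}$ of the stack of marked surfaces is constant. Its trivialization is unique once it is fixed at one marked surface.
\end{pr}

\begin{proof}
{\it Step 1. A linear family.} Let $L\subset\GL_2(\C)$ be the set of matrices with spectral radius less than $1$. By rescaling, $L$ is homotopy equivalent to $\GL_2(\C)$. Let
$$P\subset L\times(\C^2\setminus\{0\})^b$$
be the set of points $(A,v_1,\dots,v_b)$ such that the $v_i$ lie in distinct $A$-orbits. Its complement is a locally finite union of submanifolds of complex codimension $2$. So $P$ is connected, and $\det A$ induces an isomorphism $\pi_1(P)\simeq\pi_1(\C^*)$.

The space $P$ carries a marked family. One blows up $(\C^2\setminus\{0\})/\langle A\rangle$ at the images of the $v_i$, and takes for $e_i$ the class of the exceptional curve over $v_i$.

Let $P^\circ\subset P$ be the non-resonant locus. An isomorphism between two marked fibers over $P^\circ$ has a unique lift carrying each $v_i$ to $v_i'$. By Hartogs' theorem and non-resonance, this lift is a linear map conjugating $A$ to $A'$. Thus the isomorphisms are given exactly by the natural action of $\GL_2(\C)$ on $P^\circ$.

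Any marked family of generic surfaces is locally induced from $P^\circ$. To see this, blow it down, apply Lemma \ref{complete} with $b=0$, and linearize. Hence its base $S$ carries a principal $\GL_2(\C)$-bundle $Q\to S$, together with an equivariant map $Q\to P^\circ$ inducing the pulled back family.

\medskip
{\it Step 2. ${\cal C}$ is trivial over $P$.} Restrict the family built from (\ref{germ}) to a small disk $D=\{\tau=\frac12,\ |\delta|<\varepsilon\}$. Choose the $b-1$ additional points of the shell so that they avoid the first exceptional curve for one value $\delta\ne0$. The non-generic fibers over $D$ then form a countable set. So there is a circle $\{|\delta|=r\}$ in $D$ over which all fibers are generic.

Since $D$ is simply connected, the family can be marked, and ${\cal C}$ has trivial monodromy along this circle. The group $\GL_2(\C)$ is connected, so the circle lifts to a loop in $Q$. The image of this loop in $P$ satisfies $\det A=\delta$, hence it generates $\pi_1(P)$. Therefore ${\cal C}|_P\simeq P\times C$ for a discrete set $C$.

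\medskip
{\it Step 3. The trivialization extends to all families.} Again because $\GL_2(\C)$ is connected, the isomorphisms between fibers over $P^\circ$ act trivially on $C$. So the trivialization descends to every marked family of generic surfaces, compatibly with isomorphisms and base change.

Consider next a marked family which is complete at every point of a ball $S$. The covering ${\cal C}|_S$ is trivial, and $S^\circ$ is connected and dense by Lemma \ref{dense}. Hence our trivialization over $S^\circ$ extends uniquely to $S$.

An isomorphism between fibers of two such families extends locally, by completeness, to a base change from the first family to the second. This base change respects the trivializations on the dense generic locus, hence everywhere. Since every family is locally induced from a complete one, we obtain a trivialization of ${\cal C}$ on all marked families.

The only choice made was the identification of one fiber with $C$, which gives the uniqueness.
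\end{proof}

\begin{proof}[Proof of Theorem \ref{pi}]
By Proposition \ref{simply}, the stack of marked surfaces is connected and simply connected. It is a principal $W_b$-covering of $\M_b$. So $\M_b$ is connected and $\pi_1(\M_b)\simeq W_b$.

Fix a surface $X_0\in\M_b$. The isotopy classes of diffeomorphisms from $X_0$ to the fibers of a family form a covering of $\M_b$. This defines the monodromy morphism $W_b\to\pi_0(\mathrm{Diff}(X_0))$. The monodromy diffeomorphism of a loop determines the action of that loop on the markings of $X_0$. Since $W_b$ acts freely on the markings, the morphism is injective.
\end{proof}

\end{document}
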